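\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathcal{E}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\artanh}{artanh}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Enneper's Wire Bounds Exactly Three Minimal Discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Plateau's problem for the image of the circle of radius $r$ on Enneper's surface. Enneper's disc is the only solution for $r\le 1$. It is a degenerate critical point of the area at $r=1$, and two further solutions are known to exist for $1<r<\sqrt3$. We prove that there are no others, which answers a question of Nitsche on the whole range where the curve is embedded. Comparison with rescaled Enneper surfaces shows that any other solution crosses the symmetry axis at a definite distance from the origin. Three boundary identities then force its total curvature below $2\pi$, so that it is strictly stable. The count follows by continuation from the degenerate point.
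\end{abstract}

\maketitle

\section{Introduction}

Every rectifiable Jordan curve in $\mathbb{R}^3$ bounds a minimal surface of the type of the disc, but the number of such surfaces is rarely known \cite{DHS,NitscheBook}. The solution is unique if the curve projects bijectively onto a convex plane curve \cite{Rado}, or if it is analytic with total curvature at most $4\pi$ \cite{Nitsche73}. Exact counts are much harder to obtain once uniqueness fails. A notable case is that of annuli spanning two convex curves in parallel planes, which was treated by Meeks and White \cite{MW}.

The standard example of non-uniqueness for discs is Enneper's wire $\Gamma_r$, the image of the circle of radius $r$ on Enneper's surface. It is a Jordan curve for $0<r<\sqrt3$. Nitsche \cite{Nitsche68,Nitsche76} showed that it bounds at least three minimal discs for $1<r<\sqrt3$, and the question of their exact number goes back to his work, see \cite{NitscheBook}. Ruchert \cite{Ruchert} proved uniqueness for $r\le1$. Beeson and Tromba \cite{BT} identified the bifurcation at $r=1$ as a cusp catastrophe. Together with Ruchert's theorem, this local analysis gives three solutions for $r$ close to $1$, but it does not rule out secondary bifurcations or detached branches at larger $r$.

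The count three was announced for the whole range in a preprint of Beeson \cite{Beeson}. We recall that preprint as having been withdrawn, although we have not been able to confirm this, and we know of no published proof. Nothing from it is used below.

Here we prove that $\Gamma_r$ bounds exactly three minimal discs for every $r\in(1,\sqrt3)$. A solution is determined by the angle $\alpha$ that it makes with Enneper's surface along the wire. Its vertical flux, its total curvature and the height $h$ at which it crosses the axis are all explicit integrals of $\alpha$. These formulas show that a solution with total curvature at least $2\pi$ has small $|h|$. On the other hand, a family of rescaled and translated Enneper surfaces excludes all small nonzero values of $h$. The two explicit bounds do not overlap, so every solution other than Enneper's is strictly stable.

The idea of comparing total curvatures through the Gauss--Bonnet formula on the wire is due to Ruchert \cite{Ruchert}. The counting of nodal domains descends from Rad\'o \cite{Rado}, and the final continuation is of the kind used in \cite{Nitsche73,MW}. We also rely on Schoen's reflection theorem \cite{Schoen} and on the stability criterion of Barbosa and do Carmo \cite{BdC}.

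Section 2 contains the statements. The symmetry of the solutions and the lower bound on $|h|$ are obtained in Section 3. The total curvature is estimated in Section 4, and the solutions are counted in Section 5.

\section{Main results}

Enneper's surface is parameterized by
\[
X_0(u+iv)=\Big(u\big(1+v^2-\tfrac13u^2\big),\ v\big(1+u^2-\tfrac13v^2\big),\ u^2-v^2\Big).
\]
Let $\E_r$ be its restriction to $|u+iv|\le r$, and let $\Gamma_r(\theta)=X_0(re^{i\theta})$. Coordinates in $\mathbb{R}^3$ are denoted by $(x,y,z)$. The wire is invariant under the reflections in the planes $x=0$ and $y=0$, and under the half-turn
\begin{equation}\label{halfturn}
(x,y,z)\mapsto(y,x,-z).
\end{equation}

Let $D$ be the open unit disc. A \emph{minimal disc bounded by $\Gamma_r$} is a continuous map $X:\overline D\to\mathbb{R}^3$ that is harmonic and weakly conformal in $D$ and takes $\partial D$ homeomorphically onto $\Gamma_r$. Branch points are allowed. Maps that differ by a conformal or anticonformal automorphism of $D$ are identified. Since $\Gamma_r$ is analytic, $X$ is smooth on $\overline D$, see \cite{DHT}. An immersed disc is \emph{strictly stable} if the first Dirichlet eigenvalue of its Jacobi operator is positive.

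We prove the following three theorems.

\begin{theorem}\label{thm-gap}
Let $1<r<\sqrt3$. Every minimal disc $M$ bounded by $\Gamma_r$ is embedded and is symmetric in the planes $x=0$ and $y=0$. Its tangent plane is horizontal at exactly one point, and this point has the form $(0,0,h)$. If $M\ne\E_r$, then
\begin{equation}\label{gap}
h^2>\tfrac{3}{13}\,r^2(r^2-1)(9-r^2).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm-curv}
Let $1<r<\sqrt3$. Every minimal disc $M\neq\E_r$ bounded by $\Gamma_r$ satisfies $\int_M|K|\,dA<2\pi$, where $K$ is the Gauss curvature. Consequently, $M$ is strictly stable.
\end{theorem}

\begin{remark}
The total curvature of $\E_r$ is $4\pi r^2/(1+r^2)$, which exceeds $2\pi$ for $r>1$.
\end{remark}

\begin{theorem}\label{thm-three}
For every $r\in(1,\sqrt3)$, the wire $\Gamma_r$ bounds exactly three minimal discs. One is $\E_r$, which is nondegenerate and has Morse index one. The other two are strictly stable, have least area among discs, and are exchanged by \eqref{halfturn}.
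\end{theorem}

\begin{remark}
The theorem concerns surfaces of the type of the disc. We make no claim about surfaces of higher genus.
\end{remark}

Sections 3, 4 and 5 contain the proofs of these theorems, in this order. We use the abbreviations
\[
s=r^2,\qquad \sigma=1+s,\qquad a=\frac{s-1}{\sigma},\qquad b=\frac{2r}{\sigma},\qquad c=\cos2\theta .
\]
Thus $a^2+b^2=1$, and $0<a<\frac12$ for $1<r<\sqrt3$. The mean value over $\theta\in[0,2\pi]$ is denoted by $\av{\cdot}$.

\section{Proof of Theorem \ref{thm-gap}}

We first express the Weierstrass data of a solution through its boundary angle and establish the symmetry. We then prove a lemma on the nodal domains cut out by a rescaled Enneper surface. Finally, we construct rescaled surfaces that have the wire on one side.

\subsection{Step 1: Boundary data}

Put
\[
W(\mu,k)=(\mu-k)(\mu+2k)^2=\mu^3+3\mu^2k-4k^3 .
\]
On Enneper's surface, with $\mu=1+u^2+v^2$, we have
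\begin{equation}\label{implicit}
18x^2=W(\mu,1-z),\qquad 18y^2=W(\mu,1+z).
\end{equation}
Along $\Gamma_r$ we have $\mu=\sigma$ and $|\Gamma_r'|=r\sigma$. Let $T$ be the unit tangent of $\Gamma_r$. The outer conormal and a unit normal of $\E_r$ are
\begin{gather*}
\nu=\sigma^{-1}(\cos\theta-s\cos3\theta,\ \sin\theta+s\sin3\theta,\ 2rc),\\
n=(b\cos\theta,\ -b\sin\theta,\ a).
\end{gather*}

\begin{lemma}\label{lem-angle}
Let $1\le r<\sqrt3$. Every minimal disc $M$ bounded by $\Gamma_r$ is immersed up to the boundary. Its outer conormal is $\nu_M=\nu\cos\alpha+n\sin\alpha$, where $\alpha=\alpha(\theta)\in(-\pi,\pi)$, and $t=\tan(\alpha/2)$ satisfies
\begin{equation}\label{adm}
\sigma|t|<r(1-t^2)+2stc .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{implicit}, the projection of $\Gamma_r$ to the $(x,z)$-plane is the arc $\{z\le s\}$ of the boundary of the strictly convex set
\begin{equation}\label{convex}
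\sqrt{18}\,|x|\le(3+s-2z)\sqrt{s+z}.
\end{equation}
The only corner of this set lies at $z=(3+s)/2>s$. Each point of the arc has at most two preimages on $\Gamma_r$.

By the maximum principle, a point $p\in D$ projects into the interior of the convex hull of the arc. The line through this projection and the midpoint of the chord meets the arc once. Hence some plane through $X(p)$ meets $\Gamma_r$ in at most two points. A harmonic function on $D$ takes each of its critical values at least four times on $\partial D$ (Rad\'o's lemma). Therefore $p$ is not a branch point.

The vector $m=(4r\cos\theta,0,4s\cos^2\theta-\sigma)$ is an outer normal of the cylinder \eqref{convex} at $\Gamma_r(\theta)$. Hopf's lemma shows that there are no boundary branch points and that $m\cdot\nu_M>0$. Since $m\cdot\nu=2r$ and $m\cdot n=\sigma+2sc$, we obtain the first of the inequalities
\[
2r\cos\alpha+(\sigma+2sc)\sin\alpha>0,\qquad 2r\cos\alpha-(\sigma-2sc)\sin\alpha>0 .
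\]
The second follows from the first by \eqref{halfturn}. They exclude $\alpha=\pm\pi$, and together they are equivalent to \eqref{adm}.
\end{proof}

Define
\[
A=1+rte^{-2i\theta},\qquad B=1-r^{-1}te^{-2i\theta}.
\]
Inequality \eqref{adm} gives $(r|t|+1)(|t|-r)<0$ and $rtc>-\frac12$. Thus
\begin{equation}\label{AB}
|t|<r,\qquad \Re A>0,\qquad \Re B>0 .
\end{equation}
We orient $D$ so that $\theta$ increases along $\partial D$, and write
\[
dX+i\,dX^*=(1-g^2,\ -i(1+g^2),\ 2g)\,\omega ,
\]
where $X^*$ is the harmonic conjugate of $X$. The unit normal is then a positive multiple of $(2\Re g,-2\Im g,|g|^2-1)$.

\begin{lemma}\label{lem-weier}
On $\partial D$ we have
\begin{equation}\label{weier}
g=re^{i\theta}\frac BA,\qquad \omega=\frac{ire^{i\theta}A^2}{1+t^2}\,d\theta .
\end{equation}
In $D$, the function $g$ has no pole and exactly one zero $p_0$, which is simple. The height $h=z(p_0)$ is given by
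\begin{equation}\label{height}
h=\av{\Re\frac{2se^{2i\theta}AB}{1+t^2}\log\frac AB}
=r\sigma\av{\sin\alpha\ \Re\int_0^1\frac{d\tau}{\tau/A+(1-\tau)/B}} .
\end{equation}
\end{lemma}

\begin{proof}
On $\partial D$ the form $\varphi=dX+i\,dX^*$ equals $r\sigma(T+i\nu_M)\,d\theta$. Substituting $\nu_M$ into $2\omega=\varphi_1+i\varphi_2$ and $2g\omega=\varphi_3$ gives \eqref{weier}. In particular,
\begin{equation}\label{phi3}
\frac{\varphi_3}{i\,d\theta}=\frac{2se^{2i\theta}AB}{1+t^2}=r\sigma\,(bc\cos\alpha+a\sin\alpha+ib\sin2\theta).
\end{equation}
By \eqref{AB}, this function has winding number $2$, so $\varphi_3$ has exactly one zero in $D$. Since $X$ is an immersion, the zeros of $\varphi_3$ are the zeros and poles of $g$, with multiplicity. The winding number of $g$ is $1$, so the point in question is a zero of $g$.

Let $Z=z+iz^*$. Then $Z(p_0)=\frac1{2\pi i}\oint Z\,dg/g$, and $dg/g=i\,d\theta-d\log(A/B)$ on $\partial D$. We integrate by parts, take real parts and use $\av z=0$. This gives the first formula in \eqref{height}. The second follows from $A-B=\sigma te^{-2i\theta}/r$ and
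\[
\frac{\log(A/B)}{A-B}=\int_0^1\frac{d\tau}{\tau B+(1-\tau)A}. \qedhere
\]
\end{proof}

\subsection{Step 2: Symmetry}

We use the following case of Schoen's theorem \cite[Theorems 1 and 2]{Schoen}. Let $\Omega$ be a bounded convex $C^2$ domain in a plane $\Pi$. Let a $C^2$ Jordan curve in $\partial\Omega\times\mathbb{R}$ be symmetric in $\Pi$, and let its part above $\Pi$ be a graph with locally bounded slope. Then every compact immersed minimal surface that spans the curve and has its interior in $\Omega\times\mathbb{R}$ is symmetric in $\Pi$, and its part above $\Pi$ is a graph with locally bounded slope.

\begin{lemma}\label{lem-quarter}
The disc $M$ is embedded and symmetric in the planes $x=0$ and $y=0$, and $X(p_0)=(0,0,h)$. The set $Q=\{x\ge0,\ y\ge0\}\subset\overline D$ is a topological triangle. Its closed sides are $\gamma\subset\partial D$, $\gamma_x\subset\{x=0\}$ and $\gamma_y\subset\{y=0\}$, and $\gamma_x\cap\gamma_y=\{p_0\}$. The height $z$ increases strictly from $-s$ to $h$ along $\gamma_x$, and from $h$ to $s$ along $\gamma_y$. For $|z_0|<s$, the set $Q\cap\{z=z_0\}$ is an arc from $\gamma_x\cup\gamma_y$ to $\gamma$, along which $x$ and $y$ increase strictly.
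\end{lemma}

\begin{proof}
After rounding the corner of \eqref{convex}, Schoen's theorem applies with $\Pi=\{y=0\}$. By \eqref{halfturn} it also applies with $\Pi=\{x=0\}$. Hence $M$ is symmetric, and in $D$ we have
\[
\{\Im g=0\}\subset\{y=0\},\qquad \{\Re g=0\}\subset\{x=0\}.
\]
On $\partial D$, formula \eqref{weier} gives
\begin{align*}
|A|^2\Re g&=\big[r(1-t^2)+2stc-\sigma t\big]\cos\theta,\\
|A|^2\Im g&=\big[r(1-t^2)+2stc+\sigma t\big]\sin\theta,
\end{align*}
and both brackets are positive by \eqref{adm}. Thus the harmonic functions $\Im g$ and $y$ both have the sign of $\sin\theta$ on $\partial D$. The zero set of each is therefore a single regular arc with the same two endpoints. The two arcs coincide, and $\Im g$ has the sign of $y$ everywhere. The same holds for $\Re g$ and $x$. The arcs $\{x=0\}$ and $\{y=0\}$ meet only where $g=0$, so $Q$ is a triangle.

The surface meets the two planes orthogonally. Hence the derivative of $z$ along $\gamma_x$ or $\gamma_y$ vanishes only at $p_0$. Since $z$ is also monotone on $\gamma$, each level set in $Q$ is a single arc. Its tangent is parallel to $(\Im g,\Re g,0)$, which gives the monotonicity of $x$ and $y$. In particular, $X$ is injective on $Q$, and likewise on the other three quarters.
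\end{proof}

By \eqref{halfturn}, we may assume from now on that $h\ge0$.

\subsection{Step 3: Nodal domains}

For $x\ge0$ and $k\in\mathbb{R}$, let $F(x,k)$ be the largest root $\mu$ of $W(\mu,k)=18x^2$. This function is continuous and strictly increasing in $x$, and $F(0,k)=\max(k,-2k)$. For $\lambda\ge1$ and $\kappa\ge0$ we define, on the quadrant $x,y\ge0$,
\[
\Phi_{\lambda,\kappa}(x,y,z)=F(x/\lambda,1-\zeta)-F(y/\lambda,1+\zeta),\qquad \zeta=\frac{z-\kappa}{\lambda}.
\]
By \eqref{implicit}, its zero set is a piece of the minimal surface
\[
\Sigma_{\lambda,\kappa}=\lambda X_0+(0,0,\kappa),
\]
and $\Phi_{1,0}$ vanishes on $X(\gamma)$. The function $\Phi=\Phi_{\lambda,\kappa}$ increases strictly in $x$ and decreases strictly in $y$. We only need heights with $\zeta<3$. For these,
\begin{equation}\label{axis}
\begin{aligned}
&\Phi(0,0,z)>0\quad\text{if }-3<\zeta<0,\\
&\Phi(0,0,z)<0\quad\text{if }0<\zeta<3\text{ or }\zeta<-3 .
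\end{aligned}
\end{equation}

\begin{lemma}\label{lem-nodal}
Let $\lambda\ge1$ and $0\le\kappa\le h$, and put $f=\Phi_{\lambda,\kappa}\circ X$ on $Q$. A component $\mathcal D$ of $\{f\ne0\}$ that does not meet $\gamma$ must meet both $\gamma_x$ and $\gamma_y$.
\end{lemma}

\begin{proof}
Suppose that $\mathcal D$ misses $\gamma_x$. Define $\xi(y,z)>0$ by $\Phi(\xi,y,z)=0$ when $\Phi(0,y,z)<0$, and put $\xi=0$ otherwise. We claim that $\xi>0$ on $\mathcal D$. This is clear if $f<0$ on $\mathcal D$. If $f>0$ on $\mathcal D$ and $\Phi(0,y,z)\ge0$ at some $p\in\mathcal D$, then $z\le\kappa\le h$ by \eqref{axis}. The level arc through $p$ then leads to $\gamma_x$ with $y$ decreasing, so it stays in $\{f>0\}$. This contradiction proves the claim.

The continuous function $|x-\xi(y,z)|$ is positive on $\mathcal D$ and vanishes on its boundary relative to $Q$. Let $p\in\mathcal D$ be a maximum point. Near the corresponding points, $M$ and $\Sigma_{\lambda,\kappa}$ are minimal graphs over the $(y,z)$-plane. If $p\in\gamma_y$, then $0<\zeta<3$, and both graphs are smooth and even in $y$. By the strong maximum principle, $|x-\xi|$ is constant on $\mathcal D$. This is impossible, because $\mathcal D\ne Q$.

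Suppose next that $\mathcal D$ misses $\gamma_y$. We argue in the same way with graphs over the $(x,z)$-plane. The only thing to check is that $\Phi(x,0,z)>0$ on $\mathcal D$, and this is clear if $f>0$. Assume that $f<0$ on $\mathcal D$ and that $\Phi(x,0,z)\le0$ at some $p\in\mathcal D$. Then $\zeta\ge0$ or $\zeta\le-3$ by \eqref{axis}. The level arc from $p$ to $\gamma_x\cup\gamma_y$ stays in $\{f<0\}$, so it ends on $\gamma_x\setminus\{p_0\}$. If $\zeta\ge0$, then $f<0$ along $\gamma_x$ from this endpoint up to $p_0\in\gamma_y$. If $\zeta\le-3$, then $f<0$ along $\gamma_x$ from this endpoint down to $\gamma$. Both cases contradict the assumptions on $\mathcal D$.
\end{proof}

\begin{corollary}\label{cor-sign}
If $M\ne\E_r$, then $\alpha\ge0$ and $h>0$.
\end{corollary}

\begin{proof}
Take $(\lambda,\kappa)=(1,0)$, so that $f=0$ on $\gamma$. If $\alpha$ takes both signs on $\gamma$, then a positive and a negative component of $\{f\ne0\}$ both accumulate on $\gamma$. By Lemma \ref{lem-nodal}, each contains a path from $\gamma_x$ to $\gamma_y$ in $Q\setminus\gamma$. These paths are disjoint, so one of them separates the other component from $\gamma$. This is a contradiction. Hence $\alpha$ does not change sign on $\gamma$, and by symmetry it does not change sign on $\partial D$.

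The last integral in \eqref{height} has positive real part by \eqref{AB}. Since $h\ge0$, either $\alpha\ge0$ and $h>0$, or $\alpha\equiv0$. In the latter case \eqref{weier} shows that $g$ maps $D$ conformally onto $\{|g|<r\}$ and that $\omega=dg$. Thus $M=\E_r$.
\end{proof}

\subsection{Step 4: Barriers}

For $\rho\in(1,\sqrt3)$, define $w\in(0,1)$ by
\begin{equation}\label{defw}
\frac{3-\rho^2}{\rho}=\frac{2w\sqrt{3+w}}{3-w}.
\end{equation}
Let $0<U<V$ satisfy $UV=w$ and $U^2+V^2=3-w$, and put
\[
\lambda(\rho)=\frac{2\rho^2}{3-w},\qquad \kappa(\rho)=\tfrac12\lambda(V^2-U^2).
\]
Then
\begin{equation}\label{match}
\begin{gathered}
\lambda U^2+\kappa=\lambda V^2-\kappa=\rho^2,\\
\lambda U(3-U^2)=\lambda V(3-V^2)=\rho(3-\rho^2).
\end{gathered}
\end{equation}
In other words, $\Sigma_{\lambda,\kappa}$ passes through the highest and the lowest points of $\Gamma_\rho$. The function $\kappa(\rho)$ is continuous and tends to $0$ as $\rho\downarrow1$.

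\begin{lemma}\label{lem-param}
We have $1<\lambda<\rho^2$, $U<1<\rho<V$, $\kappa>\frac53(\lambda-1)$, and
\begin{equation}\label{kappa}
\kappa^2\ge\tfrac3{13}\,\rho^2(\rho^2-1)(9-\rho^2).
\end{equation}
\end{lemma}

\begin{proof}
The bound $\lambda<\rho^2$ follows from $w<1$. The left side of \eqref{defw} decreases in $\rho$, so the inequality $\rho^2>(3-w)/2$ is equivalent to $8w^2<9-w^2$. Thus $\lambda>1$. The second line of \eqref{match} now gives $U<1<\rho<V$.

By the definition of $\kappa$ and by \eqref{defw},
\[
\kappa^2=\frac{3\rho^4(1-w)(3+w)}{(3-w)^2},\qquad
\frac{\rho^2(\rho^2-1)(9-\rho^2)}4=\kappa^2\Big(1+\frac{w^2}{3(3+w)}\Big).
\]
The last factor is at most $13/12$, which proves \eqref{kappa}.

Finally, $\kappa=\lambda V^2-\rho^2>(\lambda-1)\rho^2$, and this is enough if $\rho^2\ge2$. If $\rho^2\le2$, then \eqref{kappa} gives $\kappa^2\ge\frac{21}{13}\rho^2(\rho^2-1)>\frac{25}9(\rho^2-1)^2$, and we use $\lambda<\rho^2$.
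\end{proof}

\begin{lemma}\label{lem-barrier}
Let $1<\rho\le r<\sqrt3$, and let $\Phi=\Phi_{\lambda(\rho),\kappa(\rho)}$. Then $\Phi\le0$ on $\Gamma_r\cap\{x,y\ge0\}$, and $\Phi$ does not vanish identically there.
\end{lemma}

\begin{proof}
\emph{The case $r=\rho$.} We parameterize the arc by $z\in[-s,s]$. Define $\mu(z)>1$ by
\[
\lambda^2W(\mu,1)=9(x^2+y^2)+12(z-\kappa)^2=W(\sigma,1)+12\kappa^2-24\kappa z,
\]
and put
\[
\Psi(z)=\lambda^2\zeta(3\mu^2-12-4\zeta^2)-z(3\sigma^2-12-4z^2).
\]
The last product equals $9(y^2-x^2)$. Adding and subtracting the equations \eqref{implicit} for $\Sigma_{\lambda,\kappa}$, we see that $\Phi=0$ implies $\Psi=0$. In particular $\Psi(\pm s)=0$. We shall show that $\Psi<0$ on $(-s,s)$.

We first prove that $\Psi''''<0$. Regard $Y=\mu^2$ as a function of $q=W(\mu,1)>0$, which is affine in $z$. Up to a cubic polynomial, $\Psi$ is a negative multiple of $(q-q_0)Y(q)$, where $q_0>0$ is the value of $q$ at $z=\kappa$. From $dq/d\mu=3\mu(\mu+2)$ we get
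\[
Y'=\frac2{3(\mu+2)},\qquad Y'''=\frac{4(2\mu+1)}{27\mu^3(\mu+2)^5},
\]
and hence
\[
0<-\frac{qY''''}{Y'''}\le\frac{(\mu-1)(\mu+2)}{\mu^2}+\frac{5(\mu-1)}{3\mu}\le\frac98+\frac53<4 .
\]
Thus $4Y'''+(q-q_0)Y''''>0$, as required. It follows that $\Psi(z)/(z^2-s^2)$, which is a second divided difference of $\Psi$, is concave on $[-s,s]$. It remains to show that it is positive at the endpoints, that is, $\Psi'(-s)<0<\Psi'(s)$.

Differentiation gives
\[
\Psi'=\lambda(3\mu^2-12-12\zeta^2)-\frac{48\kappa\zeta}{\mu+2}-(3\sigma^2-12-12z^2).
\]
Put $\chi=U$ at $z=s$ and $\chi=V$ at $z=-s$. Then $\zeta=\pm\chi^2$, $\mu=1+\chi^2$ and $\kappa\zeta=(s-\lambda\chi^2)\chi^2$. Using \eqref{match}, we find
\begin{align*}
\tfrac19\chi(3+\chi^2)\Psi'&=(3-2s+3s^2)\chi+(1-6s+s^2)\chi^3-r(3-s)(1-\chi^4)\\
&=(\chi-r)N(\chi),
\end{align*}
where
\[
N(\chi)=(3-s)(r\chi^3+1)-(3s-1)\chi(\chi+r).
\]
Since $U<r<V$, we need $N(U)<0$ and $N(V)<0$. By \eqref{match} and $\lambda<s$, we have $3-s<r\chi(3-\chi^2)$. Therefore
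\begin{align*}
-\frac{N(\chi)}{r\chi}&>3s-4+\chi^2+r\chi(3-3\chi^2+\chi^4)-\frac\chi r\\
&\ge3(s-1)+(\chi-1)^2(\chi^3+2\chi^2-1).
\end{align*}
This is positive for $\chi=V>1$. It is also positive for $\chi=U$. Indeed, $U+V=\sqrt{3+w}<2$ gives $1-w>(1-U)^2$, while $\lambda>1$ gives $2(s-1)>1-w$.

We have shown that $\Psi<0$, and hence $\Phi\ne0$, on $(-s,s)$. At $z=\kappa$ the function $\Phi$ has the sign of $x-y$, and $9(x^2-y^2)=\Psi(\kappa)<0$. Thus $\Phi<0$ on $(-s,s)$.

\emph{The case $r>\rho$.} We first consider the two edges of the quarter of Enneper's surface. Put $G(\lambda,d)=\lambda\chi(1-\chi^2/3)$ with $\chi=\sqrt{d/\lambda}$. Then $\partial_dG=(1-\chi^2)/(2\chi)$, which decreases in $\chi$. Let $\rho^2<d<3$.

At the point $X_0(\sqrt d)$, the inequality $\Phi<0$ means $G(1,d)<G(\lambda,d-\kappa)$. There is equality at $d=\rho^2$, and the right side has the larger derivative because $(d-\kappa)/\lambda<d$. So $\Phi<0$ at this point.

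At the point $X_0(i\sqrt d)$, the inequality $\Phi<0$ means $G(1,d)>G(\lambda,d+\kappa)$. Again there is equality at $d=\rho^2$. Whenever there is equality, the number $\chi=\sqrt{(d+\kappa)/\lambda}>1$ satisfies $\chi(3-\chi^2)<\sqrt d\,(3-d)$, so $\chi>\sqrt d$. The left side then has the larger derivative. So $\Phi<0$ at this point as well.

Now consider a point $X_0(u+iv)$ with $x,y>0$ and $|z|<3$ at which $\Phi=0$. Write it as $\lambda X_0\big((\tilde u+i\tilde v)/\ell\big)+(0,0,\kappa)$, where $\ell=\lambda^{1/3}$ and $u,v,\tilde u,\tilde v>0$. Then
\begin{align*}
x&=u\big(1-z+\tfrac23u^2\big)=\tilde u\big(\ell^2-\tfrac{z-\kappa}\ell+\tfrac23\tilde u^2\big),\\
y&=v\big(1+z+\tfrac23v^2\big)=\tilde v\big(\ell^2+\tfrac{z-\kappa}\ell+\tfrac23\tilde v^2\big).
\end{align*}
By Lemma \ref{lem-param}, $\kappa>\frac53(\lambda-1)\ge(\ell-1)(\ell^2+\ell+3)$. It follows that
\[
\ell^2-\tfrac{z-\kappa}\ell>1-z,\qquad \ell^2+\tfrac{z-\kappa}\ell<1+z,
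\]
and hence $\tilde u<u$ and $\tilde v>v$. The horizontal sections of the two surfaces have slopes $dy/dx$ equal to $u/v$ and $\tilde u/\tilde v$, and the first is the larger. Therefore, as we move outward along a horizontal section of Enneper's surface, $\Phi$ has negative derivative at each of its zeros.

Every point of the arc with $|z|\ne\rho^2$ is reached along such a section, either from $\Gamma_\rho$ or from one of the two edges, starting where $\Phi<0$. So $\Phi<0$ at these points, and continuity covers $|z|=\rho^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-gap}]
Only \eqref{gap} remains. Let $M\ne\E_r$, so that $h>0$ by Corollary \ref{cor-sign}. By \eqref{kappa}, it suffices to show that $h>\kappa(r)$. If not, then $h=\kappa(\rho)$ for some $\rho\in(1,r]$. Let $f=\Phi_{\lambda(\rho),h}\circ X$.

Near $(0,0,h)$, the surfaces $M$ and $\Sigma_{\lambda(\rho),h}$ are minimal graphs over the $(x,y)$-plane. They are even in $x$ and $y$ and have the same horizontal tangent plane. They are distinct, because $f$ is analytic in the interior of $Q$ and is not identically zero on $\gamma$. The leading term of their difference is therefore a nonzero multiple of $\Re(x+iy)^k$ with $k\ge2$ even. So there are a positive component $\mathcal D_+$ and a negative component $\mathcal D_-$ of $\{f\ne0\}$ that both have $p_0$ in their closure.

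By Lemma \ref{lem-barrier}, $\mathcal D_+$ misses $\gamma$. By Lemma \ref{lem-nodal}, it contains a path from $\gamma_x$ to $\gamma_y$, and this path separates $p_0$ from $\gamma$. Hence $\mathcal D_-$ misses $\gamma$ too, and it contains a second such path. The second path lies between $p_0$ and the first, so it separates $\mathcal D_+$ from $p_0$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm-curv}}

Let $M\ne\E_r$. By \eqref{halfturn} and Corollary \ref{cor-sign}, we may assume that $\alpha\ge0$. Put
\[
p=\av{\sin\alpha},\qquad e=\av{1-\cos\alpha},\qquad j=\av{c(1-\cos\alpha)} .
\]
The form $\varphi_3$ is holomorphic, so its integral over $\partial D$ vanishes. By \eqref{phi3}, this gives the flux identity
\begin{equation}\label{flux}
ap=bj .
\end{equation}
The next two lemmas bound the total curvature and the height in terms of these averages.

\begin{lemma}\label{lem-total}
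We have $\ \dfrac1{2\pi}\displaystyle\int_M|K|\,dA\le1+a-3e+\tfrac12j$.
\end{lemma}

\begin{proof}
Since $dT/d\theta=-(2+a)\nu+bc\,n$, the Gauss--Bonnet formula yields
\begin{equation}\label{GB}
\frac1{2\pi}\int_M|K|\,dA=1+a-(2+a)e-b\av{c\sin\alpha}.
\end{equation}
We eliminate the last term by means of $\oint g^3\omega=0$. By \eqref{weier}, this identity reads
\[
\av{\frac{e^{4i\theta}B^3}{(1+t^2)A}}=0 .
\]
Expanding $B=A-\sigma te^{-2i\theta}/r$, we obtain
\[
\Re\frac{e^{4i\theta}B^3}{A}=\cos4\theta-\frac{3+s}{r}\,tc+\frac{s^2+3s+3}{s}\,t^2-\frac{\sigma^3}{s^2}\,t^2R,
\]
where $R=1-\Re(1/A)$. We divide by $1+t^2$, take the mean, and use $\av{\cos4\theta}=0$ and $\cos4\theta=2c^2-1$. The result is
\[
b\av{c\sin\alpha}=\av{(2-k_1c^2-k_2R)(1-\cos\alpha)},
\]
with
\[
k_1=\frac{4s}{\sigma(3+s)}=\frac12+\frac{a(3-s)}{2(3+s)}\le\frac12+\frac a4,\qquad
k_2=\frac{2\sigma^2}{s(3+s)}\le2 .
\]
In view of \eqref{GB}, it suffices to prove $4+a-k_1c^2-k_2R\ge3-c/2$ pointwise. This follows from
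\begin{equation}\label{needR}
k_2R\le1+\tfrac34a+\tfrac12c(1-c).
\end{equation}

Put $\tau=rt\in[0,s)$. Then
\[
|A|^2=1+2\tau c+\tau^2,\qquad 2R=1+\frac{\tau^2-1}{|A|^2},
\]
and \eqref{adm} becomes $\sigma\tau<s-\tau^2+2s\tau c$. There are three cases.

If $c\ge0$ and $\tau\le1$, then $2R\le1$, and \eqref{needR} holds.

If $c\ge0$ and $\tau>1$, then \eqref{adm} gives $s|A|^2>\sigma\tau(1+\tau)$. Hence
\[
2R<1+\frac{s(\tau-1)}{\sigma\tau}<\frac{2s}{\sigma},\qquad k_2R<\frac{2\sigma}{3+s}\le1+\frac23a .
\]

If $c=-d<0$, then \eqref{adm} gives $\tau<1/(1+2d)$. The function $1-\tau^2-d|A|^2$ is concave in $\tau$. It equals $1-d$ at $\tau=0$, and $2d(1+d)/(1+2d)^2$ at $\tau=1/(1+2d)$. It is therefore nonnegative, so $2R\le1+c\le1+\frac12c(1-c)$. This proves \eqref{needR}.
\end{proof}

\begin{lemma}\label{lem-height}
We have $\ h/(r\sigma)\le(b-a)p+(a+b)e$.
\end{lemma}

\begin{proof}
Fix $\theta$ and regard $A$ and $B$ as functions of the angle. Inequality \eqref{adm} holds for all angles between $0$ and $\alpha(\theta)$, since the difference of its two sides is concave in $t$. Let
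\[
\psi=\frac{2se^{2i\theta}AB}{r\sigma(1+t^2)},\qquad \beta=a\cos\alpha-bc\sin\alpha .
\]
By \eqref{phi3} and direct differentiation,
\[
\partial_\alpha\psi=\beta,\qquad \psi\,\partial_\alpha\log\frac AB=1,\qquad \log\Big|\frac AB\Big|=\log r-\artanh\beta .
\]
Thus the derivative of $\Re\big(\psi\log(A/B)\big)$ is $1+\beta\log r-\beta\artanh\beta$. The mean of $\int_0^{\alpha(\theta)}\beta\,d\alpha$ vanishes by \eqref{flux}. So \eqref{height} gives
\begin{equation}\label{hint}
\frac h{r\sigma}=\av{\int_0^{\alpha(\theta)}(1-\beta\artanh\beta)\,d\alpha}\le\av{\int_0^{\alpha(\theta)}(1-\beta^2)\,d\alpha}.
\end{equation}

Put $m=b\cos\alpha+a\sin\alpha$ and $d=b(1-c)\sin\alpha\ge0$. Inequality \eqref{adm} says that $m>rd$, so $0\le d<m\le1$. We have $\beta-d=a\cos\alpha-b\sin\alpha$, whose square is $1-m^2$. Therefore
\[
1-\beta^2\le m^2+2d\sqrt{1-m^2}-d^2\le m^2+d+d(1-m^2-d).
\]
If $m\le\frac12$, the last term is at most $d(1-d)\le m(1-m)$. If $m\ge\frac12$, it is at most $\frac14(1-m^2)^2\le(1-m)^2\le m(1-m)$. In both cases $1-\beta^2\le m+d$. Inserting this in \eqref{hint} gives $h/(r\sigma)\le bp+ae+b(e-j)$, and we conclude by \eqref{flux}.
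\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-curv}]
Put $H=h/(r\sigma)$. Inequality \eqref{gap} is equivalent to
\begin{equation}\label{gapH}
H^2>\tfrac3{13}\,a(4-5a).
\end{equation}
Suppose that $\int_M|K|\,dA\ge2\pi$. Lemma \ref{lem-total} then gives
\begin{equation}\label{ej}
3e\le a+\tfrac12j .
\end{equation}

\emph{The range $0.26\le a<\frac12$.} Since $j\le e$, we get $e\le\frac25a$ from \eqref{ej}, and then $p\le\frac25b$ from \eqref{flux}. As $b>a$, Lemma \ref{lem-height} yields $H\le\frac25(a^2+b^2)=\frac25$. The right side of \eqref{gapH} is concave in $a$, and it exceeds $0.16$ at $a=0.26$ and at $a=\frac12$. This is a contradiction.

\emph{The range $0<a\le0.26$.} Put $\varepsilon=\sqrt a\le0.51$. We use the Cauchy--Schwarz inequality and $\sin^2\alpha\le2(1-\cos\alpha)$, followed by \eqref{ej} and $j\ge ap$:
\[
p^2\le\av{\frac1{1-c/2}}(2e-j)=\frac2{\sqrt3}(2e-j)\le\frac{4}{3\sqrt3}\,a(1-p).
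\]
Hence $p\le0.88\,\varepsilon(1-p/2)$, that is, $p\le0.88\,\varepsilon/(1+0.44\,\varepsilon)$. By Lemma \ref{lem-height}, \eqref{flux}, \eqref{ej} and $b\le1-a^2/2$,
\[
H\le\Big(b-\frac{5a}6+\frac{a^2}{6b}\Big)p+\frac{a(a+b)}3\le\Big(1-\frac{5a}6\Big)p+\frac{a(1+a)}3 .
\]
Consequently,
\[
\frac H\varepsilon\le\frac{0.88\,(1-\frac56\varepsilon^2)}{1+0.44\,\varepsilon}+\frac{\varepsilon+\varepsilon^3}3\le0.91-0.24\,\varepsilon .
\]
To check the last step, multiply the difference of its two sides by $1+0.44\,\varepsilon$. The product is at least
\[
0.03-0.173\,\varepsilon+0.481\,\varepsilon^2-\tfrac13\varepsilon^3-0.147\,\varepsilon^4\ \ge\ 0.03-0.173\,\varepsilon+0.272\,\varepsilon^2,
\]
and the quadratic on the right has negative discriminant.

On the other hand, \eqref{gapH} gives $H/\varepsilon>\big(\frac3{13}(4-5\varepsilon^2)\big)^{1/2}$. This function of $\varepsilon$ is concave. It exceeds $0.96$ at $\varepsilon=0$ and $0.789$ at $\varepsilon=0.51$, so it lies above $0.91-0.24\,\varepsilon$ on the whole interval. This is again a contradiction.

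Thus $\int_M|K|\,dA<2\pi$. By the theorem of Barbosa and do Carmo \cite{BdC}, a compact immersed minimal surface whose Gauss image has area less than $2\pi$ is strictly stable.
\end{proof}

\section{Proof of Theorem \ref{thm-three}}

We show that the number of solutions does not depend on $r\in(1,\sqrt3)$, and then compute it near $r=1$.

The Gauss map of $\E_r$ is a diffeomorphism onto a spherical cap. It transforms the second variation of area into the Dirichlet form of $-\Delta_{S^2}-2$ on this cap. By domain monotonicity, the second Dirichlet eigenvalue of the cap exceeds the second eigenvalue $2$ of the sphere. The first one equals $2$ for $r=1$, when the cap is a hemisphere, and is smaller for $r>1$. Hence $\E_r$ is nondegenerate of index one for $r>1$, whereas the second variation at $\E_1$ is nonnegative with a one-dimensional kernel.

We also use the standard compactness of solutions \cite{DHS,DHT}. Let $r_k\to r\in[1,\sqrt3)$, and let $X_k$ be minimal discs bounded by $\Gamma_{r_k}$ and normalized by a three-point condition. Their Dirichlet integrals are bounded by the isoperimetric inequality. By the Courant--Lebesgue lemma and boundary regularity, a subsequence converges smoothly on $\overline D$ to a minimal disc bounded by $\Gamma_r$. The limit is immersed by Lemma \ref{lem-angle}.

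\begin{lemma}\label{lem-const}
The number of minimal discs bounded by $\Gamma_r$ is finite and constant for $r\in(1,\sqrt3)$.
\end{lemma}

\begin{proof}
Fix $r$. All solutions are immersed, and they are nondegenerate by Theorem \ref{thm-curv} and the discussion above. We apply the implicit function theorem to the mean curvature of normal graphs. It shows that each solution has a neighborhood containing exactly one solution for every $r'$ close to $r$. By compactness there are finitely many solutions at $r$, and their neighborhoods contain all solutions for $r'$ close to $r$.
\end{proof}

\begin{lemma}\label{lem-local}
If $r>1$ is close enough to $1$, then $\Gamma_r$ bounds at most three minimal discs.
\end{lemma}

\begin{proof}
By Ruchert's theorem \cite{Ruchert}, $\E_1$ is the only minimal disc bounded by $\Gamma_1$. By compactness, every solution for $r$ close to $1$ is therefore a small normal graph over $\E_r$ that vanishes on the boundary.

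Let $\phi$ span the kernel of the Jacobi operator of $\E_1$, and write the graph function as $\delta\phi+\phi^\perp$ with $\phi^\perp$ orthogonal to $\phi$. The second variation is positive definite on the complement of $\phi$. Lyapunov--Schmidt reduction eliminates $\phi^\perp$ and leaves a smooth reduced area $\mathcal A_r(\delta)$ on a fixed interval around $0$. Its critical points correspond to the solutions. At each of them, $\mathcal A_r''$ has the sign of the first eigenvalue of the Jacobi operator.For $r>1$, the point $\delta=0$ is a nondegenerate local maximum of $\mathcal A_r$. By Theorem \ref{thm-curv}, every other critical point is a nondegenerate local minimum. Two such minima must have a local maximum between them, so there is at most one on each side of $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-three}]
Lemmas \ref{lem-const} and \ref{lem-local} show that there are at most three solutions for every $r\in(1,\sqrt3)$. The Douglas--Rad\'o solution has least area among discs, so it differs from the unstable disc $\E_r$. By Theorem \ref{thm-gap}, its height $h$ is nonzero. Its image under \eqref{halfturn} has the same area and has height $-h$, so it is a third solution. Both are strictly stable by Theorem \ref{thm-curv}.
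\end{proof}

\end{document}
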